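# Identity Testing with Subcube Conditioning Is as Easy as Uniformity Testing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q$ be an arbitrary known distribution on $[m_1]\times\dots\times[m_n]$. We show that $\tilde O(\sqrt{m_1+\dots+m_n}/\varepsilon^2)$ subcube conditional samples suffice to test whether an unknown distribution equals $q$ or is $\varepsilon$-far from it. This is optimal up to logarithmic factors, already for uniform $q$. On $\{0,1\}^n$ it improves the best known bound from $\tilde O(n/\varepsilon^2)$ to $\tilde O(\sqrt n/\varepsilon^2)$, answering a question of Canonne, Chen, Kamath, Levi and Waingarten. For uniformity on $[m]^n$ it improves $\tilde O(m^{21}\sqrt n/\varepsilon^2)$ to $\tilde O(\sqrt{mn}/\varepsilon^2)$, answering a question of Chen and Marcussen.

## 1. Introduction

Let $\Omega=[m_1]\times\dots\times[m_n]$ with all $m_i\ge2$, and put $M=\sum_i m_i$. A *subcube* is obtained by fixing the values of some coordinates. The *subcube oracle* for a distribution $p$ takes a subcube $C$ and returns an independent sample from $p$ conditioned on $C$ [CRS15, BC18]. We only query subcubes of positive probability.

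In *identity testing* we are given a description of $q$ and a subcube oracle for $p$. With probability at least $2/3$ we must accept if $p=q$ and reject if $d_{\rm TV}(p,q)\ge\varepsilon$. *Uniformity testing* is the case of uniform $q$.

### Previous results

| Problem | Best upper bounds | Lower bound |
|---|---|---|
| Uniformity on $\{0,1\}^n$ | $\tilde O(\sqrt n/\varepsilon^2)$ [CCKLW21] | $\Omega(\sqrt n/\varepsilon^2)$ [CDKS17, DDK19] |
| Identity on $\{0,1\}^n$ | $\tilde O(n/\varepsilon^2)$ [AFL24] | $\Omega(\sqrt n/\varepsilon^2)$ |
| Uniformity on $[m]^n$ | $\tilde O(m^{21}\sqrt n/\varepsilon^2)$ [CM24], $\tilde O(n\sqrt m/\varepsilon^2)$ [BCŠV23] | $\Omega(\sqrt{mn}/\varepsilon^2)$ [BGKV21] |

The first identity tester on the hypercube used $\tilde O(n^2/\varepsilon^2)$ queries [BC18]. Near-linear bounds were obtained under assumptions on $q$ in [BCŠV23], and for all $q$, even unknown, in [AFL24].

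Canonne et al. [CCKLW21] asked whether their uniformity bound extends to arbitrary known distributions and arbitrary product domains. Chen and Marcussen [CM24] asked for the complexity of uniformity testing as a function of $n$, $m$ and $\varepsilon$. We settle both questions up to logarithmic factors.

### New results

Write $h(a,b)=(\sqrt a-\sqrt b)^2$ and $H^2(p,q)=\sum_x h(p(x),q(x))$. By Cauchy–Schwarz, $d_{\rm TV}\le H$.

**Theorem 1.** For every distribution $q$ on $\Omega$ and every $\varepsilon\in(0,1]$, there is a tester that makes
$$O\!\left(\frac{\sqrt M}{\varepsilon^2}\,\log^7\frac M\varepsilon\right)$$
subcube queries to $p$, in two rounds. With probability at least $2/3$, it accepts if $p=q$ and rejects if $H(p,q)\ge\varepsilon$. In particular, the rejection guarantee holds if $d_{\rm TV}(p,q)\ge\varepsilon$.

The known lower bound extends routinely to unequal alphabets, as we show in Section 7.

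**Proposition 2.** For $\varepsilon\le1/72$, uniformity testing on $\Omega$ requires $\Omega(\sqrt M/\varepsilon^2)$ subcube queries.

A stronger oracle allows conditioning on any product set $A_1\times\dots\times A_n$. For this oracle, [AFL24] gives $\tilde O(\log|\Omega|/\varepsilon^2)$ queries.

**Corollary 3.** With the stronger oracle, $\tilde O(\sqrt{\log|\Omega|}/\varepsilon^2)$ queries suffice for identity testing.

*Proof.* Encode each symbol in binary and apply Theorem 1. A subcube of the encoded domain pulls back to a product set. ∎

These are bounds on queries. We make no claim about running time, or about the case in which $q$ is also unknown.

### Approach

Our argument resembles the lower bound of Chakraborty, Chakraborty, Kumar and Meel for approximate counting with a conditional sampler [CCKM23]. Their hard instance is a random set of hidden density. They mark each query according to whether it is near the critical scale. They compare the answers to unmarked queries with an explicit auxiliary distribution, charge marked queries separately, and sum with a chain rule.

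Their instance also illustrates the obstacle to identity testing. Let $q$ be uniform on a random subset of $\{0,1\}^n$ of size $2^\ell$, and let $p$ be uniform on a random half of that subset. Informally, fixing far fewer than $\ell$ random coordinates of a sample leaves samples that look uniform, while fixing many more leaves a single point. So a restriction of random depth usually misses the difference.

Our algorithm has a similar accounting. We fix the coordinates of a sample in random order and compare the process with an auxiliary product measure. When the comparison breaks down, we declare the step *critical* and start a new block. The proof then has three parts.

1. A whole block can be tested at roughly the price of one binary coordinate, with a separate charge for its last step (Sections 2–4). This assumes nothing about the correlations of $p$.
2. For every $q$, the total charge is $\tilde O(\sqrt M)$ (Section 5).
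3. A Hellinger chain rule sums the blocks (Section 6).

The potential argument is a variant of the pinning lemma [Mon08, RT12], which was used for parallel sampling in [AGR24]. Truncating overlaps comes from the conditional second moment method, as in [RXZ19]. The chain rule is of the type proved by Jayram [Jay09], and the allocation of samples is Levin's [Lev87].

### Conventions

Fix a sufficiently large absolute constant $C_0$, and set
$$\Lambda=\lceil C_0\log_2(M/\varepsilon)\rceil,\qquad \alpha=2^{-\Lambda},\qquad T=n\Lambda,\qquad w=\lceil n/\sqrt M\rceil .$$
Let $R$ be the least power of two with $R\ge\Lambda^5\sqrt M/\varepsilon^2$.

The symbol $\lesssim$ hides absolute constants that do not depend on $C_0$. By increasing $C_0$, we can make $1/\Lambda$ as small as we wish. The same holds for $\alpha$ times any fixed polynomial in $M$, $1/\varepsilon$ and $\Lambda$.

For a kernel $K$, a function $f$ and a signed measure $\sigma$ on a finite set, write
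$$\langle\sigma,f\rangle=\sum_x\sigma(x)f(x),\qquad K\sigma(x)=\sum_yK(x,y)\sigma(y),\qquad K[\sigma]=\langle\sigma,K\sigma\rangle .$$
All kernels are symmetric and entrywise nonnegative, but need not be positive semidefinite. Let $\operatorname{supp}K=\{x:K(x,\cdot)\not\equiv0\}$.

We use two facts about a sum $S$ of independent random variables.

* **Chernoff.** If the summands lie in $[0,1]$ and $t\ge6\,\mathbb ES$, then $\Pr[S\ge t]\le2^{-t}$.
* **Feige [Fei06].** If the summands are nonnegative with means at most $1$, then $\Pr[S<\mathbb ES+1]\ge1/13$. By reflection and scaling, if each summand lies in an interval of length at most $b$, then $\Pr[S\ge\mathbb ES-b]\ge1/13$.

## 2. Checks

In this section and the next, $\nu$ is a known distribution and $\mu$ an unknown distribution on a finite set $X$.

A *check* is a kernel $K$ such that $K\nu\le1$ everywhere on $X$ and $\mathbb E_{\nu\otimes\nu}K^2\le1$. Put $B=\max K$. The check is *$k$-quiet* for $\mu$ if there is a set $D\subseteq\operatorname{supp}K$ with
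$$\mu(D)\le\frac1k\qquad\text{and}\qquad K[\mu1_{D^c}-\nu]\le18\Lambda\Big(\frac1k+\frac B{k^2}\Big).$$
Every check is $1$-quiet, as $D=\operatorname{supp}K$ shows.

**Lemma 4.** For every check and every integer $2\le k\le R$, there is a test using $O(k\Lambda)$ samples from $\mu$ with the following guarantees. If $\mu=\nu$, it rejects with probability at most $\alpha$. If the check is not $k$-quiet, it rejects with probability at least $1/2$.

*Proof.* If $B>k$, replace $K$ by $(k/B)K$. Now $K\le k$, and $K$ is still a check. If the original check is not $k$-quiet, then
$$K[\mu1_{D^c}-\nu]>18\Lambda/k\quad\text{for all }D\subseteq\operatorname{supp}K\text{ with }\mu(D)\le1/k.\tag{1}$$

Draw $X_1,\dots,X_k$ and $Y_1,\dots,Y_k$ from $\mu$, with empirical distributions $\hat X$ and $\hat Y$. Put
$$U=K\hat Y,\qquad Z=\langle\hat X-\nu,\,K(\hat Y-\nu)\rangle .$$
Raise an *alarm* if $\max_jU(X_j)\ge\Lambda$ or $Z\ge\Lambda/k$. For each fixed $x$, the value $U(x)$ is a sum of independent $[0,1]$-valued variables, and $\mathbb EU(x)=K\mu(x)$.

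Suppose $\mu=\nu$. Then $Z$ is the average of $k^2$ uncorrelated values of the doubly centered kernel, so $\mathbb EZ^2\le k^{-2}$. By Chernoff and Chebyshev, the alarm probability is at most $k\alpha+\Lambda^{-2}\le10^{-4}$.

Now suppose (1) holds, and let $D=\{x:K\mu(x)>2\Lambda\}$. We show that the alarm probability is at least $4\cdot10^{-4}$.

*Case 1: $\mu(D)>10^{-3}/k$.* Some $X_j$ lies in $D$ with probability at least $1-\exp(-10^{-3})$. For $x\in D$, the variance of $U(x)$ is at most its mean, so $\Pr[U(x)<\Lambda]\le2/\Lambda\le1/2$. The claim follows.

*Case 2: $\mu(D)\le10^{-3}/k$.* Let $\mu',\hat X',\hat Y'$ be the unnormalized restrictions of $\mu,\hat X,\hat Y$ to $D^c$. Put
$$S=K[\mu'-\nu],\qquad g=K(\hat Y'-\nu),\qquad V=\langle\mu'-\nu,g\rangle,\qquad Z'=\langle\hat X'-\nu,g\rangle .$$
Then $S>18\Lambda/k$ and $\Pr[Z\ne Z']\le0.002$.

By symmetry, $V=\langle\hat Y'-\nu,K(\mu'-\nu)\rangle$, so $\mathbb EV=S$. On $D^c$ the function $K(\mu'-\nu)$ takes values in $[-1,2\Lambda]$. By Feige's inequality, $V\ge S-3\Lambda/k$ with probability at least $1/13$.

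Let $\tilde g=\min(g,12\Lambda)$. Since $-1\le g\le U\le k$, Chernoff gives $\mathbb E\langle\mu',g-\tilde g\rangle\le k\alpha^{12}$. By Markov's inequality and a union bound, with probability at least $1/26$ over the $Y$'s we have both
$$V\ge S-3\Lambda/k\qquad\text{and}\qquad\langle\mu',g-\tilde g\rangle\le1/k .$$

Fix such $Y$'s. By Feige's inequality again, $\langle\hat X',\tilde g\rangle\ge\langle\mu',\tilde g\rangle-13\Lambda/k$ with probability at least $1/13$. In that event
$$Z'\ge V-1/k-13\Lambda/k\ge S-17\Lambda/k>\Lambda/k .$$
So the alarm probability is at least $1/338-0.002>4\cdot10^{-4}$.

The test repeats the experiment $O(\Lambda)$ times and rejects if the frequency of alarms is at least $2\cdot10^{-4}$. ∎

The *score* of a check is $r=1/k$, where $k\le R$ is the largest power of two for which the check is $k$-quiet. By definition,
$$r\le\frac1R+\sum_{k\in\{2,4,\dots,R\}}\frac2k\,\mathbf 1[\text{the check is not $k$-quiet}].\tag{2}$$

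## 3. Comparing the masses of many rare events

We want to compare $\mu(C_j)$ with $\nu(C_j)$, on average over many events $C_j$ that may have exponentially small probability. The natural quadratic statistic can have enormous variance, so we truncate it. The bias caused by truncation is then detected by sampling inside the events $C_j$.

Write $\mu_j,\nu_j$ for the distributions conditioned on $C_j$. A *family* is a finite list of triples $(C_j,\pi_j,G_j)$ such that:

* $C_j\subseteq X$, $\nu(C_j)>0$ and $\pi_j\ge0$;
* $G_j$ is a $\{0,1\}$-valued kernel that vanishes outside $C_j\times C_j$;
* $G_j[\nu_j]\ge1/2$.

Define
$$K=\sum_j\frac{\pi_jG_j}{\nu(C_j)},\qquad\omega=\sum_j\pi_j1_{C_j},\qquad\bar\omega=\sum_j\pi_j\nu(C_j).$$
The family *has cost* $\theta>0$ if
$$\omega\le\theta\ \text{ on }\operatorname{supp}K\qquad\text{and}\qquad\bar\omega\cdot\max K\le\theta^2 .$$

Since $K\nu\le\omega$ and $\mathbb E_{\nu\otimes\nu}K^2\le\bar\omega\max K$, the kernel $K/\theta$ is then a check. We call it the *root check*.

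The *member check* of $j$ is the following kernel on $C_j$, used to compare $\mu_j$ with $\nu_j$:
$$K_j(x,y)=\tfrac15\big(4g_j(x)g_j(y)+1-G_j(x,y)\big),\qquad g_j=G_j\nu_j .$$
It takes values in $[0,1]$, so it is a check.

**Lemma 5.** Consider a family of cost $\theta$. Let $r_*$ be the score of its root check and $r_j$ the scores of its member checks. Then
$$\sum_j\pi_j\,h\big(\mu(C_j),\nu(C_j)\big)\lesssim\Lambda\Big(\theta r_*+\sum_{j:\,\mu(C_j)>0}\pi_j\,\mu(C_j)\,r_j\Big).$$

*Proof.* We may assume $\bar\omega>0$. Let $D$ witness the score $r_*$, and put $\mu'=\mu1_{D^c}$. Write
$$a_j=\mu(C_j),\qquad a_j'=\mu'(C_j),\qquad b_j=\nu(C_j),\qquad S_j=G_j[\mu'-\nu]/b_j .$$
Since $\max(K/\theta)\le\theta/\bar\omega$,
$$\sum_j\pi_jS_j=K[\mu'-\nu]\le18\Lambda\big(\theta r_*+\theta^2r_*^2/\bar\omega\big).\tag{3}$$

If $a_j>0$, put $\eta_j=\mu_j(D)$ and $\rho_j=\Lambda r_j+\eta_j$. If $a_j=0$, put $\rho_j=1$. Because $D\subseteq\operatorname{supp}K$, we have $\sum_j\pi_j\mu(C_j\cap D)=\langle\mu1_D,\omega\rangle\le\theta r_*$. Therefore
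$$\mathcal E:=\sum_j\pi_ja_j\rho_j\le\theta r_*+\Lambda\sum_{j:\,a_j>0}\pi_ja_jr_j.\tag{4}$$

We claim that for each $j$ there is $d_j\ge0$ with
$$S_j\ge\frac{d_j^2}{8b_j}-O(a_j\rho_j),\qquad h(a_j,b_j)\le2\min\Big(d_j,\frac{d_j^2}{b_j}\Big)+O(a_j\rho_j).\tag{5}$$
We drop the subscript $j$ from scalars while proving this.

*Case 1: $\rho>1/1600$.* Take $d=b$. Expanding $G_j[\mu'-\nu]$ gives $S\ge b/2-2a$. Also $h(a,b)\le a+b$. This proves (5).

*Case 2: $\rho\le1/1600$.* Here $a'>0$. Take $d=|a'-b|$, and let $\mu_j'=\mu'1_{C_j}/a'$ and $\delta=\mu_j'-\nu_j$.

On subprobability measures, the map $\sigma\mapsto K_j[\sigma-\nu_j]$ is $2$-Lipschitz in $\ell_1$. Since $\|\mu_j'-\mu_j\|_1=2\eta$, the definition of $r_j$ gives
$$K_j[\delta]\le36\Lambda r_j+2(r_j+2\eta)\le38\rho .$$
The measure $\delta$ has total mass zero, so $5K_j[\delta]=4\langle\delta,g_j\rangle^2-G_j[\delta]$. On $C_j$ we have $\mu'-\nu=(a'-b)\nu_j+a'\delta$. Using $G_j[\nu_j]\ge1/2$ and $2|uv|\le u^2/4+4v^2$,
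$$bS=d^2G_j[\nu_j]+2a'(a'-b)\langle\delta,g_j\rangle+a'^2G_j[\delta]\ \ge\ \frac{d^2}4-5a'^2K_j[\delta]\ \ge\ \frac{d^2}4-190\rho\,a'^2 .$$
Now $a'^2\le d^2+2ab$ and $190\rho\le1/8$, which gives the first part of (5). For the second part,
$$h(a,b)\le2h(a',b)+2h(a,a')\le2\min(d,d^2/b)+2a\eta .$$

To finish, let $\Gamma=\sum_j\pi_jd_j^2/b_j$. By (3) and (5),
$$\Gamma\lesssim(\Lambda\theta r_*+\mathcal E)+\Lambda\theta^2r_*^2/\bar\omega.\tag{6}$$
By (5) and Cauchy–Schwarz,
$$\sum_j\pi_jh(a_j,b_j)\lesssim\min\big(\Gamma,\sqrt{\bar\omega\Gamma}\big)+\mathcal E .$$
If the bracketed term in (6) is the larger of the two, then $\Gamma\lesssim\Lambda\theta r_*+\mathcal E$. Otherwise $\sqrt{\bar\omega\Gamma}\lesssim\sqrt\Lambda\,\theta r_*$. In both cases (4) completes the proof. ∎

The next lemma constructs suitable truncations from a second moment bound under $\nu$ alone.

**Lemma 6.** Let $(C_j,\pi_j)$ be a nonempty list with $\pi_j\nu(C_j)\ge\alpha^2$ for all $j$ and $\sum_j\pi_j\nu(C_j)\le1$. Put
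$$L=\sum_j\frac{\pi_j1_{C_j\times C_j}}{\nu(C_j)},\qquad\theta^2=\mathbb E_{\nu\otimes\nu}L^2 .$$
The list can be split into at most $3\Lambda$ parts, each of which forms a family of cost $12\theta$ for suitable kernels $G_j$.

*Proof.* Define $\omega$ and $\bar\omega$ as above. Choose $j$ with probability $\pi_j\nu(C_j)/\bar\omega$, and then draw $x,y$ independently from $\nu_j$. The pair $(x,y)$ has density $L/\bar\omega$ with respect to $\nu\otimes\nu$, so $\mathbb EL(x,y)=\theta^2/\bar\omega$.

The integral operator $\mathsf L$ on $L^2(\nu)$ with kernel $L$ is positive semidefinite, has norm at most $\theta$, and satisfies $\mathsf L1=\omega$. Hence
$$\mathbb E\,\omega(x)=\frac{\langle1,\mathsf L^21\rangle_{L^2(\nu)}}{\langle1,\mathsf L1\rangle_{L^2(\nu)}}\le\theta .$$

Let $G(x,y)$ be the indicator that $\omega(x)\le12\theta$, $\omega(y)\le12\theta$ and $L(x,y)\le12\theta^2/\bar\omega$ all hold. By Markov's inequality, $\Pr[G=0]\le1/4$. So the indices with $G[\nu_j]\ge1/2$ carry at least half of $\bar\omega$. With $G_j=G\cdot1_{C_j\times C_j}$, they form a family of cost $12\theta$.

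Remove these indices and repeat. Each removal at least halves $\bar\omega$ and does not increase $\theta$. After $2\Lambda+1$ rounds nothing remains. ∎

## 4. Blocks

### The pinning walk

A *pin* is a pair $e=(i,a)$ with $a\in[m_i]$. It defines the subcube $C_e=\{x:x_i=a\}$. There are $M$ pins. A *node* $v$ is a sequence of pins, $|v|$ is its length, and $C_v$ is the intersection of its subcubes. Write $p_v,q_v$ for the distributions conditioned on $C_v$, and put
$$P_v(e)=p_v(C_e),\qquad Q_v(e)=q_v(C_e).$$
Note that $\sum_eQ_v(e)=n$.

The *$q$-walk* starts at the empty node and draws $x\sim q$. It then repeatedly appends the pin $(i,x_i)$, where each $i\in[n]$ is uniform and independent, with repetitions allowed. It visits $v$ with probability $\bar q(v)=n^{-|v|}q(C_v)$, and it moves from $v$ to $ve$ with probability $Q_v(e)/n$. If $v$ extends $u$, write $\bar q(v\mid u)=\bar q(v)/\bar q(u)$. The $p$-walk and $\bar p$ are defined in the same way.

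A step from $v$ to $ve$ is *rare* if $Q_v(e)<\alpha$. Both walks stop after their first rare step or after $T$ steps, and the node reached is called *terminal*. Every nonterminal node has $q(C_v)>0$.

### Critical nodes

All definitions in this subsection depend only on $q$. Fix a nonterminal node $u$. The auxiliary product weights at $u$ and the associated overlap are
$$z_e=Q_u(e)+\alpha,\qquad\kappa(x,y)=\frac1n\sum_e\frac{\mathbf 1[x,y\in C_e]}{z_e}.$$
For $v=ue_1\cdots e_s$, we write $s=s(v)$ and put
$$z(v)=\prod_{t=1}^s z_{e_t},\qquad\lambda_v=\frac{q_u(C_v)}{z(v)},\qquad G_v(x,y)=\mathbf 1\big[x,y\in C_v,\ \kappa(x,y)^s\le\exp(16)\big],$$
with the convention $0^0=1$.

Call $v$ *critical* if its last step is rare, or $\lambda_v<1/16$, or $G_v[q_v]<1/2$. The node $u$ itself is not critical. For nonterminal $v$, let $\beta_v$ be the probability that the $q$-walk moves from $v$ to a critical node.

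The *block* starting at $u$ ends at the first later node $\tau$ of the walk for which at least one of the following holds:

* **(a)** $\tau$ is terminal or $s(\tau)=w$;
* **(b)** $\tau$ is critical;
* **(c)** $\sum_{u\preceq v\prec\tau}\beta_v\ge8$.

The nodes $v$ with $u\preceq v\prec\tau$ are *interior*. The first block starts at the empty node. Each later block starts at the end of the previous one, unless that end is terminal.

For interior $v$, let $\xi_v$ be the probability that the next step of the $q$-walk ends the block. If $v$ has an interior child, then the children that end the block are exactly the critical ones, so $\xi_v=\beta_v$. By (c), therefore,
$$\sum_{v\text{ interior}}\xi_v\le9\quad\text{along every path from }u.\tag{7}$$

We also need a tilted walk. For $x,y\in C_u$ with $\kappa(x,y)>0$, start at $u$ and append independent pins with law $\mathbf 1[x,y\in C_e]/(nz_e\kappa(x,y))$. This walk visits $v$ with probability
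$$t_{xy}(v)=\frac{n^{-s}\,\mathbf 1[x,y\in C_v]}{z(v)\,\kappa(x,y)^s}.\tag{8}$$
If $\kappa(x,y)=0$, then no proper extension of $u$ has both $x$ and $y$ in its subcube. In that case put $t_{xy}(u)=1$ and $t_{xy}(v)=0$ for $v\ne u$.

### The families of a block

**Lemma 7.** Let $v$ range over all possible interior nodes of the block starting at $u$. The triples $(C_v,\,n^{-s(v)}\xi_v,\,G_v)$ form a family for $q_u$ on $C_u$, of cost $12\exp(8)$.

*Proof.* Interior nodes are not critical, so $G_v[q_v]\ge1/2$.

For fixed $x\in C_u$, the number $n^{-s}\mathbf 1[x\in C_v]$ is the probability of visiting $v$ when pinning random coordinates of $x$. So (7) gives $\omega\le9$. The block ends exactly once, so $\bar\omega=\sum_v\bar q(v\mid u)\xi_v=1$.

Finally, by $\lambda_v\ge1/16$, the definition of $G_v$, (8) and (7),
$$K(x,y)=\sum_v\frac{n^{-s}\xi_v\,G_v(x,y)}{\lambda_v\,z(v)}\le16\exp(16)\sum_v\xi_v\,t_{xy}(v)\le144\exp(16).\qquad∎$$

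We call this the *block family*.

To handle the last step, fix an interior node $v$. Let $E_v$ be the set of pins $e$ such that the step from $v$ to $ve$ ends the block and is not rare. Apply Lemma 6 on $C_v$, with $\nu=q_v$, the sets $C_{ve}$ for $e\in E_v$, and weights $1/n$. The lemma applies because $\alpha/n\ge\alpha^2$. It gives at most $3\Lambda$ *exit families* at $v$, each of cost $12\theta_v$, where
$$\theta_v^2=\frac1{n^2}\sum_{e,f\in E_v}\frac{q_v(C_e\cap C_f)^2}{Q_v(e)Q_v(f)}=\frac1{n^2}\sum_{e,f\in E_v}Q_v(e)\frac{Q_{ve}(f)^2}{Q_v(f)}.\tag{9}$$
If $E_v$ is empty, there are no exit families and $\theta_v=0$. Each summand in (9) is at most $Q_{ve}(f)$, so $\theta_v^2\le M/n$.

A walk that traverses a block from $u$ to $\tau$ *collects* the following weighted checks.

| Check | Subcube | Weight |
|---|---|---|
| Root check of the block family | $C_u$ | $1$ |
| Member check in the block family of each visited interior node $v$ | $C_v$ | $\xi_v$ |
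| Root check of each exit family at each visited interior node $v$ | $C_v$ | $\theta_v$ |
| Member check of $\tau$ in its exit family, if the last step is not rare | $C_\tau$ | $1$ |

For a collected check $c$, let $\mathrm{wt}(c)$ be its weight. Let $r(c)$ be its score when $p$ and $q$ are conditioned on its subcube. The total weight of one block is at most
$$11+3\Lambda\sum_v\theta_v\le11+3\Lambda w\sqrt{M/n}\lesssim\Lambda\sqrt M.\tag{10}$$

**Lemma 8.** Suppose $\bar p(u)>0$, and let $H_u^2=\sum_\tau h(\bar p(\tau\mid u),\bar q(\tau\mid u))$, summed over all possible ends of the block starting at $u$. Then, for the $p$-walk through this block,
$$H_u^2\lesssim\mathbb E_p\Big[\Lambda\sum_c\mathrm{wt}(c)\,r(c)+\mathbf 1[\text{the last step is rare}]+M\alpha\,s(\tau)\ \Big|\ u\Big].$$

*Proof.* For an end $\tau=ve$, the triangle inequality for square roots gives
$$h\big(\bar p(\tau\mid u),\bar q(\tau\mid u)\big)\le\frac{2Q_v(e)}n\,h\big(\bar p(v\mid u),\bar q(v\mid u)\big)+\frac{2\bar p(v\mid u)}n\,h\big(P_v(e),Q_v(e)\big).$$
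The second term is omitted if $\bar p(v)=0$.

The first terms sum to $2\sum_vn^{-s}\xi_v\,h(p_u(C_v),q_u(C_v))$. By Lemmas 5 and 7, this is at most $O(\Lambda)$ times the expected weighted score of the checks in the first two rows of the table.

For the second terms, fix $v$ and apply Lemma 5 to each exit family at $v$. Summing over $v$, the pins in the sets $E_v$ contribute at most $O(\Lambda)$ times the expected weighted score of the checks in the last two rows.

For rare steps, use $h(P_v(e),Q_v(e))\le P_v(e)+\alpha$. This gives the remaining two terms. ∎

## 5. The total weight is $\tilde O(\sqrt M)$

All probabilities in this section refer to the $q$-walk. Define the potential
$$\Phi(v)=\sum_e\ln\big(1+Q_v(e)/\alpha\big)\in[0,M\Lambda],$$
and put
$$\chi(u,v)=\sum_e\frac{(Q_v(e)-Q_u(e))^2}{Q_u(e)+\alpha}.$$
If the walk is started at $u$ and stopped at any stopping time, at a node $\tau$, then
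$$\mathbb E\,\chi(u,\tau)\le4\,\mathbb E[\Phi(u)-\Phi(\tau)].\tag{11}$$
To see this, fix $e$. Since $Q_v(e)$ is a martingale, the ratio $y=(Q_\tau(e)+\alpha)/(Q_u(e)+\alpha)$ has mean $1$. Moreover,
$$y-1-\ln y=\int_1^y\frac{t-1}t\,dt\ge\frac{(y-1)^2}{2\max(1,y)}\ge\frac{(Q_\tau(e)-Q_u(e))^2}{4(Q_u(e)+\alpha)}.$$
Taking expectations and summing over $e$ proves (11).

**Lemma 9.** For the block starting at any nonterminal node $u$, either (a) holds at its end $\tau$ with probability at least $1/4$, or $\mathbb E[\Phi(u)-\Phi(\tau)]\ge n/(8w)$.

*Proof.* We have $\mathbb E\sum_{u\preceq v\prec\tau}\beta_v=\Pr[\tau\text{ is critical}]\le1$. So (c) holds with probability at most $1/8$.

The numbers $z_e/(n+M\alpha)$ form a distribution on pins, and no possible end of the block extends another. Hence
$$\mathbb E\,\lambda_\tau^{-1}\le\sum_\tau n^{-s}z(\tau)\le(1+M\alpha/n)^w\le2.\tag{12}$$
So $\lambda_\tau<1/16$ with probability at most $1/8$.

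Suppose that (a) has probability less than $1/4$. Then $G_\tau[q_\tau]<1/2$ with probability at least $1/2$. Given $\tau$, draw $x,y$ independently from $q_\tau$, and set
$$F=s(\tau)\ln\kappa(x,y).$$
Here $\kappa(x,y)>0$, because $x$ and $y$ share a pin. By the definition of $G_\tau$, we have $\Pr[F>16]\ge1/4$.

Next we bound the lower tail of $F$. The triple $(\tau,x,y)$ has probability
$$n^{-s}\,q_u(x)\,q_u(y)\,\mathbf 1[x,y\in C_\tau]\,/\,q_u(C_\tau).$$
By (8),
$$\mathbb E\big[\lambda_\tau\exp(-F)\big]=\sum_{x,y}q_u(x)q_u(y)\sum_\tau t_{xy}(\tau)\le1 .$$
With (12) and Cauchy–Schwarz, this gives $\mathbb E\exp(-F/2)\le\sqrt2$. Since $\max(-F,0)\le2\exp(-F/2)$,
$$\mathbb EF\ge4-2\sqrt2>1.$$

On the other hand, $F\le s(\tau)(\kappa-1)$. The numbers $Q_\tau(e)+\alpha$ and the numbers $z_e$ both sum to $n+M\alpha$, so
$$\mathbb E[\kappa\mid\tau]=\frac1n\sum_e\frac{Q_\tau(e)^2}{z_e}\le\frac1n\sum_e\frac{(Q_\tau(e)+\alpha)^2}{z_e}=1+\frac{M\alpha+\chi(u,\tau)}n .$$
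Thus $1\le\frac wn\big(M\alpha+\mathbb E\chi(u,\tau)\big)$, and so $\mathbb E\chi(u,\tau)\ge n/(2w)$. Now apply (11). ∎

**Lemma 10.** From the start of any block, the expected total weight of all remaining blocks is $\lesssim\Lambda^2\sqrt M$.

*Proof.* Let $J$ be the number of remaining blocks. At most $1+T/w$ of them satisfy (a). The expected drop of $\Phi$ in each block is nonnegative by (11), and the total drop is at most $M\Lambda$. Summing Lemma 9 over the blocks gives
$$\mathbb EJ\le4(1+T/w)+8wM\Lambda/n .$$
If $n\ge\sqrt M$, this is $\lesssim\Lambda\sqrt M$. If $n<\sqrt M$, then $J\le T\le\Lambda\sqrt M$ directly.

Let $\Delta_v$ be the expected drop of $\Phi$ in one step from $v$. In (9), use
$$Q_{ve}(f)^2\le2Q_v(f)^2+2\big(Q_{ve}(f)-Q_v(f)\big)^2,$$
and note that $Q_v(f)\ge(Q_v(f)+\alpha)/2$ for $f\in E_v$. Applying (11) to a single step, we get
$$\theta_v^2\le2\xi_v^2+\frac4n\sum_{e\in E_v}\frac{Q_v(e)}n\,\chi(v,ve)\le2\xi_v^2+\frac{16\Delta_v}n .$$

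Sum over the at most $T$ interior nodes that the walk visits. We have $\mathbb E\sum_v\xi_v=\mathbb EJ$ and $\mathbb E\sum_v\Delta_v\le M\Lambda$. By Cauchy–Schwarz,
$$\mathbb E\sum_v\theta_v\le2\,\mathbb EJ+4\sqrt{TM\Lambda/n}\lesssim\Lambda\sqrt M .$$
The total weight is at most $11J+3\Lambda\sum_v\theta_v$, and the lemma follows. ∎

Choose $N=C_1\Lambda^2\sqrt M$, with $C_1$ an absolute constant independent of $C_0$, so that $N$ bounds both (10) and the expectation in Lemma 10.

At the first block end where the accumulated weight exceeds $3jN$, it is at most $(3j+1)N$. By Markov's inequality, the remaining weight then exceeds $2N$ with probability at most $1/2$. By induction on $j$,
$$\Pr[\text{total weight}>3\Lambda N]\le2^{-\Lambda}=\alpha.\tag{13}$$

## 6. The tester

A *run* is a walk stopped at the first block end that is terminal or at which the accumulated weight exceeds $3\Lambda N$. Every run has total weight at most
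$$W:=4\Lambda N\lesssim\Lambda^3\sqrt M .$$
A run *fails* if it takes a rare step or leaves some coordinate unpinned. By (13) and a union bound,
$$\Pr\nolimits_q[\text{fail}]\le\alpha+TM\alpha/n+n(1-1/n)^T\le3M\Lambda\alpha.\tag{14}$$

**Lemma 11.** Summing over the checks collected in a run of the $p$-walk,
$$H^2(p,q)\lesssim\Lambda\,\mathbb E_p\sum_c\mathrm{wt}(c)\,r(c)+\Pr\nolimits_p[\text{fail}]+TM\alpha .$$

*Proof.* Let $\ell$ range over the possible last nodes of a run. For every $x$ we have $\sum_\ell n^{-|\ell|}\mathbf 1[x\in C_\ell]=1$. Unless the run fails, $C_\ell$ is a single point. Since $h(a,b)\le a+b$,
$$H^2(p,q)=\sum_\ell n^{-|\ell|}\sum_{x\in C_\ell}h(p(x),q(x))\le\sum_\ell h(\bar p(\ell),\bar q(\ell))+\Pr\nolimits_p[\text{fail}]+\Pr\nolimits_q[\text{fail}].\tag{15}$$

The block boundaries of all possible runs form a tree, whose leaves are the nodes $\ell$. On each branch, prune the tree below the first node $u$ with $\bar q(u)>4\bar p(u)$. The original leaves below such a node contribute at most
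$$\bar p(u)+\bar q(u)\le5\,h(\bar p(u),\bar q(u))$$
to the last sum in (15).

Every internal node $u$ of the pruned tree satisfies $0<\bar q(u)\le4\bar p(u)$. Summing over its children $\tau$ and expanding the squares,
$$\sum_\tau h(\bar p(\tau),\bar q(\tau))-h(\bar p(u),\bar q(u))=\sqrt{\bar p(u)\bar q(u)}\;H_u^2\le2\bar p(u)H_u^2 .$$
At the root, $h(1,1)=0$. Telescoping gives
$$\sum_\ell h(\bar p(\ell),\bar q(\ell))\le10\sum_u\bar p(u)H_u^2,$$
where $u$ ranges over the block starts of runs with $\bar p(u)>0$.

Now apply Lemma 8. A run has at most $T$ steps. It has at most one rare step, and that step makes it fail. Together with (14) and (15), this proves the lemma. ∎

**The algorithm.** For each $k\in\{2,4,\dots,R\}$, perform $R/k$ independent trials of the following form.

1. Draw $x\sim p$, and generate a run by pinning random coordinates of $x$. This uses one query.
2. If the run fails, reject.
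3. Select one collected check $c$ with probability $\mathrm{wt}(c)/W$. With the remaining probability, end the trial.
4. Run the test of Lemma 4 for $c$ with parameter $k$, sampling from $p$ conditioned on the subcube of $c$. Reject if that test rejects.

Accept if no trial rejects.

**Proof of Theorem 1.**

*Queries.* Each value of $k$ uses $O(R\Lambda)$ queries. The total is $O(R\Lambda\log R)=O(\Lambda^7\sqrt M/\varepsilon^2)$. The queries of step 1 form the first round and those of step 4 form the second. Every queried subcube contains the corresponding sample $x$, so it has positive probability.

*Completeness.* There are fewer than $R$ trials. If $p=q$, then by (14) and Lemma 4 the rejection probability is at most $R(3M\Lambda+1)\alpha\le1/3$.

*Soundness.* Suppose $H(p,q)\ge\varepsilon$. Let $\sigma_k$ be the probability that a trial with parameter $k$ rejects. Failed runs always reject, so $\sigma_2\ge\Pr_p[\text{fail}]$. By the same fact and Lemma 4,
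$$\sigma_k\ge\frac1{2W}\,\mathbb E_p\sum_c\mathrm{wt}(c)\,\mathbf 1[c\text{ is not $k$-quiet}].$$
Combining these bounds with (2) and Lemma 11 gives
$$\varepsilon^2\lesssim\frac{\Lambda W}R\Big(1+\sum_k\frac Rk\,\sigma_k\Big)+TM\alpha .$$
By the choice of $R$, we have $\Lambda W/R\lesssim\varepsilon^2/\Lambda$. For $C_0$ large enough, it follows that $\sum_k(R/k)\sigma_k\ge2$. The trials are independent, so the algorithm accepts with probability at most $\exp(-2)<1/3$. ∎

## 7. The lower bound

**Proof of Proposition 2.** We apply Paninski's construction [Pan08] in each coordinate. Let $q$ be uniform, let $\delta=12\varepsilon\le1/6$, and put $\delta_i=\delta\sqrt{m_i/M}$.

Split $[m_i]$ into pairs, leaving one symbol over if $m_i$ is odd. Let $\zeta_i$ take the values $+1$ and $-1$ on each pair, in an independent random order, and the value $0$ on a leftover symbol. Define
$$p_\zeta(x)=q(x)\prod_i\big(1+\delta_i\zeta_i(x_i)\big).$$

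*Distance.* Let $x\sim q$ and $S=\sum_i\delta_i\zeta_i(x_i)$. The variables $\zeta_i(x_i)$ are independent and symmetric, and each is nonzero with probability at least $2/3$. So $\mathbb ES^2\ge2\delta^2/3$ and $\mathbb ES^4\le3(\mathbb ES^2)^2$. By Hölder's inequality,
$$\mathbb E|S|\ge\frac{(\mathbb ES^2)^{3/2}}{(\mathbb ES^4)^{1/2}}\ge\frac\delta3 .$$
By orthogonality, $\mathbb E(p_\zeta/q-1-S)^2\le\exp(\delta^2)-1-\delta^2\le\delta^4$. Hence, for every $\zeta$,
$$d_{\rm TV}(p_\zeta,q)\ge\tfrac12(\delta/3-\delta^2)\ge\varepsilon .$$

*Indistinguishability.* All these distributions are products with full support. A subcube query can therefore be simulated by overwriting the fixed coordinates of an ordinary sample. So it suffices to consider $t$ ordinary samples.

For independent $\zeta,\zeta'$, the sum $\sum_{i,a}\zeta_i(a)\zeta_i'(a)$ is twice a sum of at most $M/2$ independent uniform signs. Thus
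$$1+\chi^2\big(\mathbb E_\zeta\,p_\zeta^{\otimes t}\,\big\|\,q^{\otimes t}\big)=\mathbb E_{\zeta,\zeta'}\prod_i\Big(1+\frac{\delta^2}M\sum_a\zeta_i(a)\zeta_i'(a)\Big)^t\le\exp\Big(\frac{t^2\delta^4}M\Big).$$
A successful tester needs this divergence to be bounded away from zero. Hence $t=\Omega(\sqrt M/\varepsilon^2)$. ∎
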